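\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Oa}{O_{\rm an}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Inviscid limit under weak suction]{Long-time inviscid limit of flow past an obstacle under weak suction}
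\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations with viscosity $\nu$ outside an analytic obstacle, with no tangential slip and a steady suction of strength $V$ at the wall. We prove that if $\sqrt\nu\ll V\ll1$, then on every finite time interval the solutions converge to the Euler flow past the impermeable obstacle. The convergence is uniform up to the wall once the asymptotic suction profile is added. The free stream, the circulation and the initial vorticity may be large, the vorticity of the Euler datum being supported away from the wall. No sign condition is imposed on the slip velocity or on the pressure gradient. The proof is an energy estimate in a tangentially analytic norm whose radius does not vanish in finite time.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cO\subset\mathbb R^2$ be the exterior of a real-analytic Jordan curve. We study the vanishing viscosity limit of
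\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=0,\qquad \operatorname{div}u=0\quad\text{in }\cO,\\
&u|_{\partial\cO}=V\mathbf s,\qquad u\to u_\infty(t)\ \text{ at infinity}.
\end{aligned}\right.
\end{equation}
Here $u_\infty$ is a smooth free stream and $V>0$ is a constant. The field $\mathbf s$ is the irrotational sink of flux $2\pi$ that is normal to the wall and decays at infinity. For a disk the suction is uniform.

When $V=0$, the validity of the inviscid limit is a long-standing problem, see Kato \cite{Ka}. It holds for a short time if the data are analytic near the wall or the vorticity vanishes there, by Sammartino--Caflisch \cite{SC}, Maekawa \cite{Ma} and the later works \cite{BNNT,KVW2,NN}. The Prandtl expansion behind these results cannot be continued indefinitely. For the flow past a cylinder the Prandtl equations develop a singularity, which signals separation \cite{KVW1,vDS}.

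In his paper of 1904, Prandtl \cite{Pr} observed that separation from a cylinder can be prevented by removing a little fluid through the wall. Boundary layer theory predicts that a suction large compared with $\sqrt\nu$ is enough. The layer should then have the asymptotic suction profile $U(1-e^{-Vy/\nu})$, where $U$ is the slip velocity of the outer flow and $y$ the normal variable \cite{SG}. This leads to the question that we address: \emph{does a steady suction which disappears with the viscosity enforce the inviscid limit for all time?}

The existing theory for the Navier--Stokes equations concerns suction that is independent of $\nu$. After the work of Alekseenko \cite{Al}, the expansion with the profile above was justified by Temam--Wang \cite{TW}, Gie--Hamouda--Temam \cite{GHT} and Mazzucato--Wang--Wei \cite{MWW}. These expansions hold for a short time. The energy method behind them needs $|U|/V$ to be small, so that Hardy's inequality and the viscosity absorb the shear of the layer. The recent steady result \cite{M5} also assumes that the suction dominates the slip. For slip of arbitrary size, Yang--Martinez--Mazzucato--Vasseur \cite{YMMV} bound the dissipation and the distance to the Euler flow, but their bound on this distance does not tend to zero with $\nu$. For the steady Prandtl equations with suction, see \cite{LW}.

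The restriction on $|U|/V$ has a physical origin. This ratio is the Reynolds number of the layer, and it is unbounded in the question above. Computations show that the suction profile becomes unstable when it exceeds about $5.4\times10^4$ \cite{Ho}. A rigorous analysis of such Tollmien--Schlichting instabilities is given in \cite{GGN}. Uniform Sobolev estimates should therefore not be expected. The usual analytic estimates tolerate instabilities, but they consume the radius of analyticity at a rate of order one and stop after a short time. The Gevrey stability theorems of G\'erard-Varet--Maekawa--Masmoudi \cite{GMM1,GMM2} treat concave layers on a flat impermeable wall. On an obstacle, $U$ changes sign in general.

In this paper we answer the question affirmatively, for vorticity initially supported away from the wall.

\bigskip
\noindent{\bf Notations.} Let $\mathcal F$ map $\{|w|>1\}$ conformally onto $\cO$, with $\mathcal F(\infty)=\infty$. We use the coordinates
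\[
X=\mathcal F(e^{y-ix}),\qquad (x,y)\in\mathbb T\times\mathbb R_+,\quad \mathbb T=\mathbb R/2\pi\mathbb Z,
\]
and put $J=|\partial_xX|^2$, $q=1/J$. These functions are positive and analytic up to the wall $y=0$, where their values are denoted by $J_w,q_w$. Regarding $x,y$ as functions of $X$, we have $\mathbf s=-\nabla y$. We write $D=-i\partial_x$, $\jb k=(1+k^2)^{1/2}$, and $\hat f_k$ for Fourier coefficients in $x$. We fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Finally,
\[
\delta=\nu/V,\qquad \eps=\nu/V^2,\qquad Y=y/\delta,\qquad\text{so that}\qquad \delta=\eps V,\quad \nu=\delta^2/\eps .
\]

The velocity and the vorticity $\omega=\partial_{X_2}u^1-\partial_{X_1}u^2$ are related by
\begin{equation}\label{BS}
u=\psi_y\nabla x-(\psi_x+V)\nabla y,\qquad \psi=\psi_\infty+G(J\omega).
\end{equation}
Here $\psi_\infty=\Gamma y+(c_1(t)\cos x+c_2(t)\sin x)\sinh y$. The $c_j$ are determined by $u_\infty$, and the constant $\Gamma$ by the conserved circulation at infinity. The operator $G$ inverts $\partial_x^2+\partial_y^2$ with Dirichlet condition. On the $k$-th mode its kernel is $-\frac12\int_{|y-y'|}^{y+y'}e^{-|k|r}dr$. Then \eqref{NS} reads
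\begin{equation}\label{vort}
J\omega_t+\psi_y\omega_x-(\psi_x+V)\omega_y=\nu(\omega_{xx}+\omega_{yy}),\qquad \psi_y|_{y=0}=0 .
\end{equation}
The \emph{Euler flow $u^E$ with suction $V_\infty\ge0$} is given by \eqref{BS} with $V=V_\infty$, and its vorticity is transported by $u^E$. Its slip velocity is $U^E=\psi^E_y|_{y=0}$. For $V_\infty=0$ this is the usual flow past an impermeable obstacle.

\begin{definition}\label{data}
Let $\Gamma\in\mathbb R$ and $\omega_0\in C_c^\infty(\cO)$. The Euler flow starts from $\omega_0$, and we put $U_0=U^E|_{t=0}$. The Navier--Stokes flow $u^\nu$ starts from the vorticity
\[
\omega_0+\delta^{-1}q\,b^{\rm in}(x)\,\Theta^{\rm in}(Y),\qquad \Theta^{\rm in}(Y)=e^{-Y}\chi(\sqrt\eps\,Y).
\]
The amplitude $b^{\rm in}$ is fixed by the no-slip condition, that is, $\hat b^{\rm in}_k\int_0^\infty e^{-\delta|k|Y}\Theta^{\rm in}dY=\hat U_{0,k}$.
\end{definition}

If $U_0=0$, the added layer is absent. This covers an obstacle accelerated smoothly from rest, and a vortex dipole with compactly supported velocity that travels towards the wall.

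\begin{theorem}\label{main}
For any data as above and any $T>0$ there are $c,C>0$ with the following property. Let $\nu\to0$ along a sequence, and let $V=V(\nu)$ satisfy
\[
c^{-1}\sqrt\nu\le V\le c,\qquad V\to V_\infty .
\]
Then the Euler flow with suction $V_\infty$ exists on $[0,T]$, with bounded vorticity that vanishes near the wall. We have $u^\nu\to u^E$ in $L^\infty(0,T;L^2_{\rm loc}(\overline\cO))$, and uniformly away from the wall. Moreover
\begin{align}
\limsup_{\nu\to0}\big\|u^\nu-u^E+e^{-Vy/\nu}U^E\nabla x\big\|_{L^\infty((0,T)\times\cO)}&\le C\limsup_{\nu\to0}\frac{\sqrt\nu}{V},\label{unif}\\
\limsup_{\nu\to0}\Big\|\frac\nu V\,J\omega^\nu\big|_{y=0}-U^E\Big\|_{L^2(0,T;L^\infty(\mathbb T))}&\le C\limsup_{\nu\to0}\frac{\nu}{V^2}.\label{shear}
\end{align}
\end{theorem}

\begin{corollary}
If $V\to0$ and $V/\sqrt\nu\to\infty$, then for every $T>0$ the solutions converge on $[0,T]$ to the Euler flow past the impermeable obstacle, and the left sides of \eqref{unif} and \eqref{shear} are zero.
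\end{corollary}

\begin{remark}
The theorem includes both ends of the range. For $V=c^{-1}\sqrt\nu$ it gives the inviscid limit with a suction of Prandtl size. For fixed $V\le c$ it justifies the expansion of \cite{TW} at arbitrarily large Reynolds number of the layer. The constant $c$ depends on $T$, and we do not claim that the lower bound on $V$ is necessary. The theorem does not cover $V=0$, nor suction distributions other than $\mathbf s$.
\end{remark}

The proof has three ingredients. First, the profile is a function of $Y$ multiplied by $U(t,x)$. Weighting the vorticity by the reciprocal of the vorticity profile makes the shear term skew-symmetric up to lower order terms, whatever the sign of $U$. This is Rayleigh's cancellation, used for convex or concave profiles in \cite{Br,GMM2,GMV,MW} and for the exponential Hartmann profile in \cite{XY}. Our weight has a Gaussian tail, as in \cite{Ma}, and satisfies a Hamilton--Jacobi inequality that controls the lifting of vorticity by the outer flow.

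Second, the no-slip condition produces a vorticity flux at the wall, for which we use a formula of the type in \cite{An,Ma}. At frequencies $|k|\lesssim1/\eps$ this flux is small because of a cancellation. At higher frequencies we remove it with a weight that vanishes at the wall, and we pay for this with the kinetic energy inequality.

Third, the remaining losses of derivatives are either proportional to the radius of analyticity or arbitrarily small. We can therefore let the radius decay exponentially at a large rate, as for example in \cite{LYZ}, with a correction depending on the solution as in \cite{Ch}.

Section \ref{s:ap} states the \emph{a priori} estimate. Section \ref{s:out} treats the flow away from the wall, and Sections \ref{s:vort} and \ref{s:bd} treat the layer. The proofs are concluded in Section \ref{s:end}. Some elementary inequalities are proved in Appendix \ref{s:app}.

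\section{The \emph{a priori} estimate}\label{s:ap}

For fixed $\nu$ and $V$ we use the classical two-dimensional theory \cite{La}. After subtracting a smooth solenoidal lifting of the data at the wall and at infinity, the solution is global and unique in $C([0,T];H^2)\cap L^2(0,T;H^3)$, and it is smooth for $t>0$. Its vorticity decays rapidly at infinity. Since $\partial_x$ commutes with the boundary conditions $\psi=\psi_y=0$, every $\partial_x^j\omega$ belongs to $C([0,T];L^2)\cap L^2(0,T;H^1)$ near the wall.

\subsection{Decomposition of the vorticity}
Let $d>0$ be small and $\kappa=\chi(y/d)$. The outer part of the flow is
\[
\omega^o=(1-\kappa)\omega,\qquad \psi^o=\psi_\infty+G(J\omega^o),\qquad U=\psi^o_y|_{y=0}.
\]
It satisfies
\begin{equation}\label{outeq}
\partial_t\omega^o+u\cdot\nabla\omega^o-\nu\Delta\omega^o=-\mathfrak e,\qquad
\mathfrak e=-q\big[\big((\psi_x+V)\kappa'+\nu\kappa''\big)\omega+2\nu\kappa'\omega_y\big].
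\end{equation}

To describe the layer, put $z=\eps Y$ and $\gamma(t)=\gamma_0e^{-\lambda t}$, and define
\begin{equation}\label{weight}
\phi=\int_0^z\Big(1-\frac{z'}{z_0}\Big)_+dz'+\gamma(t)z^2,\qquad g=\partial_z\phi,\qquad m=e^{\phi/\eps},\qquad \Theta=1/m .
\end{equation}
The constants $d,z_0,\gamma_0\in(0,1]$ and $\lambda>0$ are fixed in Section \ref{s:out}. We have $m_Y=gm$, $g|_{Y=0}=1$ and $\Theta\le e^{-\gamma y^2/\nu}$. Also $\Theta\le e^{-Y/2}$ for $z\le z_0$, and $\Theta\le e^{-z_0/(2\eps)-\gamma\eps Y^2}$ for $z\ge z_0$. Hence, for small $\eps$,
\begin{equation}\label{mom}
\int_0^\infty\jb Y^j\Theta^{1/2}dY+\sup_Y\jb Y^j\Theta\le C_j,\qquad \Theta\ge e^{-2Y}\ \text{ on }[0,1],
\end{equation}
with absolute constants $C_j$. Directly from \eqref{weight},
\begin{equation}\label{gfacts}
|1-g|\le Cz,\qquad |g_Y|\le C\eps,\qquad z^2\le Czg,\qquad g^2\le2+4zg .
\end{equation}

We introduce the profile $\Omega$ and the remainder $\xi$ by
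\begin{equation}\label{defb}
\Omega=q\kappa\, b(t,x)\,\Theta,\qquad \hat b_k\int_0^\infty e^{-\delta|k|Y}\kappa\Theta\,dY=\hat U_k,\qquad \xi=\delta\kappa\omega-\Omega .
\end{equation}
Both are supported in $y\le2d$. Let $\cG$ be the Dirichlet inverse of $\Delta_\delta=\partial_Y^2+\delta^2\partial_x^2$, with kernels $\cG_k(Y,Y')=-\frac12\int_{|Y-Y'|}^{Y+Y'}e^{-\delta|k|r}dr$. Put
\[
\Psi=\delta^{-1}\psi^o+\cG(J\Omega),\qquad (\bar u,\bar v)=(\Psi_Y,-\Psi_x),\qquad \varphi=\cG(J\xi).
\]
Then $\psi=\delta(\Psi+\varphi)$. The choice of $b$ gives $\bar u=\bar v=0$ at $Y=0$. The no-slip condition becomes
\begin{equation}\label{constr}
\int_0^\infty e^{-\delta Y|D|}(J\xi)\,dY=0,\qquad\text{that is,}\qquad \varphi=\varphi_Y=0\ \text{ at }Y=0 .
\end{equation}
By \eqref{vort}, the remainder solves
\begin{equation}\label{xieq}
J\xi_t+\partial_xF_1+\partial_YF_2=\eps^{-1}\partial_Y(\xi_Y+\xi)+\nu\xi_{xx}+S,
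\end{equation}
where
\begin{gather*}
F_1=\bar u\xi+\varphi_Y(\Omega+\xi),\qquad F_2=\bar v\xi-\varphi_x(\Omega+\xi),\\
S=-J\Omega_t-\bar u\Omega_x-\bar v\Omega_Y+\eps^{-1}\partial_Y(\Omega_Y+\Omega)+\nu\Omega_{xx}+\delta J\mathfrak e .
\end{gather*}

\subsection{Norms}
We write $|f|_s=\|f(\cdot,Y)\|_{H^s(\mathbb T)}$ and $|f|=|f|_0$ for norms in $x$ at fixed $Y$. The norm and the inner product of $L^2(dx\,dY)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. An integral without a differential is taken over $Y\in\mathbb R_+$.

Let $\Lambda(k)=\min(|k|,1/\nu)$. This function is subadditive and satisfies
\begin{equation}\label{Lam}
|k|\le\Lambda+\nu k^2,\qquad k^2\le\Lambda(\Lambda+\nu k^2).
\end{equation}
For small $\sigma>0$ and a radius $\rho(t)\le\sigma$ we set
\[
A_1=\jb{\sigma D}^4e^{\rho\Lambda(D)},\qquad A_0=\jb{\eps D}^{-2}A_1 .
\]
For small $\theta>0$ we fix a smooth nondecreasing function $\zeta(Y)$ such that
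\[
\zeta=\theta Y\ \text{ near }0,\qquad \zeta=1\ \text{ for }Y\ge\theta^4,\qquad \theta\min(Y,1)\le\zeta\le1 .
\]

\begin{definition}
For $i=0,1$ let $\xi_i=A_i\xi$, $\varphi_i=A_i\varphi$ and $h_i=m\xi_i$. Let $Z_0=1$, $Z_1=\zeta$ and $W_i=mZ_i^2$. We define
\begin{gather*}
\cE_i=(JW_i\xi_i,\xi_i),\qquad \cK_i=\int W_i|\xi_i|_{1/2}^2,\qquad \cL_i=\int W_i|\Lambda^{1/2}\xi_i|^2,\\
\cD_i=\frac1\eps\int Z_i^2\big(\Theta|\partial_Yh_i|^2+zg\,m|\xi_i|^2\big)+\nu\int W_i|\partial_x\xi_i|^2,
\end{gather*}
and
\[
\cE_2=\|\partial_Y\varphi_1\|^2+\delta^2\|\partial_x\varphi_1\|^2,\qquad \cD_2=\eps^{-1}\|\xi_1\|^2,\qquad \cP=\eps^{-1}\|\jb Y^3\zeta\xi_1\|^2 .
\]
\end{definition}

The radius solves
\begin{equation}\label{rho}
\rho'=-\rho\,(\mu+\cD_0),\qquad \rho(0)=\sigma,
\end{equation}
with $\mu$ a large constant. Since $\Lambda$ is bounded, $\cD_0$ is Lipschitz in $\rho$ with a constant integrable in $t$. So \eqref{rho} has a unique solution. Put $M_0=\|\omega_0\|_{L^1(\cO)}+\|\omega_0\|_{L^\infty(\cO)}+1$.

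\begin{theorem}[\emph{A priori} estimate]\label{apriori}
The parameters $d,z_0,\gamma_0,\lambda,\sigma,\mu,\theta$ and a constant $C'$ can be chosen, depending only on the data and on $T$, so that the following holds for all sufficiently small $\eps$ and $V$. If $T_*\le T$ and
\begin{equation}\label{boot}
\|\omega^o\|_{L^1(\cO)}+\|\omega^o\|_{L^\infty(\cO)}\le M_0,\qquad \cE_0(t)+\int_0^t\cD_0\,dt'\le\sqrt\eps\qquad\text{on }[0,T_*],
\end{equation}
then
\begin{equation}\label{concl}
\|\omega^o\|_{L^1(\cO)}+\|\omega^o\|_{L^\infty(\cO)}\le M_0-\tfrac12,\qquad \cE_0(t)+\int_0^t\cD_0\,dt'\le C'\eps\qquad\text{on }[0,T_*].
\end{equation}
\end{theorem}

In Sections \ref{s:out}--\ref{s:bd} we assume \eqref{boot}. In particular
\[
\rho_1:=\sigma e^{-\mu T-1}\le\rho\le\sigma .
\]
The parameters are chosen in the order listed in the theorem, and $\eps,V$ are taken small at the end. Note that $\delta\le\eps$ and $\nu=\eps V^2$ are then small too. Constants denoted by $C$ are independent of $\nu,V,\sigma,\mu,\theta$. Constants denoted by $C_*$ may depend on $\sigma,\mu,\theta$. We write $o(1)$ for a quantity bounded by $C_*(\eps^{1/4}+V)$. Thus $C_*\sqrt{\cE_0}=o(1)$.

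For a coefficient $a(t,x,Y)$ we write $a=\Oa(w)$, with $w=w(t,Y)\geq 0$, if for every $N$
\[
\sum_k\jb k^Ne^{\rho_*\Lambda(k)}|\hat a_k|\le C_Nw\qquad\text{for }0\le y\le2d .
\]
Here $\rho_*\le1$ is fixed in Section \ref{s:out}, and we take $\eps\le\sigma\le\rho_*$. Such bounds multiply and are preserved by $\partial_x$. For small $\rho_*$, the functions $J,q$ and their first two $y$-derivatives are $\Oa(1)$.

We shall use three groups of inequalities, proved in Appendix \ref{s:app}. The kernels satisfy
\begin{equation}\label{ker}
\begin{gathered}
|\cG_k|\le\min(Y,Y'),\qquad |k\cG_k-l\cG_l|\le|k-l|\min(Y,Y'),\\
|\partial_Y\cG_k|\le\min(1,Y'/Y),\qquad |\partial_Y\cG_k+\mathbf 1_{Y'>Y}|\le\delta|k|Y' .
\end{gathered}
\end{equation}
If $a=\Oa(w)$ and $|s|\le1$, then $R_a=A_iaA_i^{-1}-a$ satisfies
\begin{equation}\label{comm}
|R_af|_s\le Cw\min\big\{\sigma|f|_s,\ \rho|f|_s+|f|_{s-1}\big\},\qquad\text{and so}\qquad |A_i(af)|_s\le Cw|A_if|_s .
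\end{equation}
Finally, for $|s|\le1$,
\begin{equation}\label{prod}
|A_i(f_1f_2)|_s\le C_*\big(|A_if_1|_s|A_0f_2|_{-1}+|A_0f_1|_{-1}|A_if_2|_s\big).
\end{equation}

\section{The flow away from the wall}\label{s:out}

We first show that an exponentially small amount of vorticity separates the layer from the outer flow. This makes the coefficients in \eqref{xieq} analytic. Put $\psi^b=\psi-\psi^o=\delta\cG(J\Omega+J\xi)$.

\begin{lemma}\label{outer}
There are $d,c_*,\rho_*>0$ such that, for small $\eps$ and $V$,
\begin{gather}
|u|\le C,\qquad |\psi^b_x|\le C\delta,\qquad |\psi_y^b|\le C\min(1,\delta/y),\label{o1}\\
\mathfrak e=\Oa(e^{-c_*/\nu}),\qquad \omega^o,\ U,\ U_t,\ b,\ \bar u=\Oa(1),\qquad \Psi,\ \bar v=\Oa(Y).\label{o2}
\end{gather}
The first inequality in \eqref{concl} holds, and $\int_\cO|X||\omega^o|\,dX\le C$. The numbers $d,c_*,\rho_*$ and the constants in these estimates do not depend on $z_0,\gamma_0,\lambda$.
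\end{lemma}

\begin{proof}
Choose $y_0\le e^{-3}$ such that $\omega_0=0$ for $y\le y_0$. By \eqref{boot} and the standard bounds for the Biot--Savart law \cite{Yu}, the velocity with stream function $\psi^o$ is bounded and log-Lipschitz. Since $\psi^o_x$ vanishes on the wall, there is $C_0>2$, independent of $d$, such that
\[
q|\psi^o_x|\le(C_0-2)\,y\log(1/y)\qquad\text{for }y\le y_0 .
\]
Let $\ell(y)=\log\log(1/y)$, which is decreasing. Define $d$ and $d_1<d/2$ by
\[
\ell(4d)=\ell(y_0)+C_0T+1,\qquad \ell(d_1)=\ell(d/2)+C_0T+1 .
\]

Since $\omega^o$ is supported in $y\ge d$, we have $|\hat U_k|\le Ce^{-d|k|}$. By \eqref{mom}, the integral in \eqref{defb} is at least $1/(C\jb k)$. Hence $|\hat b_k|\le C\jb ke^{-d|k|}$. Using $A_0\ge\sigma^4\jb D^2$ and $\cE_0\le\sqrt\eps$, we obtain $\int\jb Y|J(\Omega+\xi)|_2\le C$ for small $\eps$. Now \eqref{ker} gives \eqref{o1}. In particular, for small $V$,
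\begin{equation}\label{drift}
|q(\psi_x+V)\ell'|\le C_0-1\qquad\text{for }d_1\le y\le y_0 .
\end{equation}

After the change of scale $(t,X)=\nu(t',X')$, the vorticity solves a heat equation with unit diffusion and bounded drift. The initial vorticity vanishes on $d_1/2\le y\le y_0$ if $\nu$ is small. So the interior parabolic estimates \cite{LSU} apply there up to $t=0$. By \eqref{boot} and $\Theta\le e^{-\gamma y^2/\nu}$, the $L^2$ norm of $\omega$ on $d_1/2\le y\le2d_1$ is at most $C_*\nu^{-1/2}e^{-\gamma d_1^2/(8\nu)}$. The local boundedness estimate loses only a power of $\nu$. It gives $|\omega|\le1$ on $y=d_1$ for small $\nu$.

Choose $c_*>0$ with $3c_*q(\ell')^2\le\frac12$ on $d_1\le y\le y_0$. By \eqref{drift}, the functions
\[
B_1=\exp\Big(\frac{3c_*}\nu\big(C_0t+\ell(y)-\ell(d_1)\big)\Big),\qquad
B_2=\exp\Big(\frac{3c_*}\nu\big(C_0t+\ell(y_0)-\ell(y)\big)\Big)
\]
are supersolutions of \eqref{vort} in this strip for small $\nu$. The maximum principle gives $|\omega|\le B_1+M_0B_2$. Therefore $|\omega|\le(1+M_0)e^{-3c_*/\nu}$ for $d/2\le y\le4d$. Interior regularity for bounded solutions of the Navier--Stokes equations \cite{Se}, applied at the scale $\nu$, then yields
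\begin{equation}\label{gap}
|\nabla^ju|\le C_j\nu^{-j},\qquad |\nabla^j\omega|\le C_je^{-2c_*/\nu}\qquad\text{for }d\le y\le3d .
\end{equation}

Take $\rho_*\le\frac12\min(d,c_*)$. Since $e^{\rho_*\Lambda}\le e^{c_*/(2\nu)}$, the bounds on $\mathfrak e$ and $\omega^o$ in \eqref{o2} follow. The function $\omega^o$ vanishes near the wall, so \eqref{outeq} gives
\[
\|\omega^o(t)\|_{L^r}\le\|\omega_0\|_{L^r}+Ce^{-c_*/\nu},\qquad r=1,\infty.
\]
This is the first inequality in \eqref{concl}. As $u$ is bounded, the same equation bounds the first moment of $|\omega^o|$. Testing \eqref{outeq} with the harmonic function $e^{-|k|y-ikx}$ gives $|\partial_t\hat U_k|\le C\jb ke^{-d|k|}$.

It remains to bound $\psi^o$ for $y\le2d$. For $y'\ge3d$, the kernel of $G$ and its $y$-derivative are bounded by $ye^{-d|k|}$ and $e^{-d|k|}$. For $y'\le3d$ they are bounded by $y$ and $1$, and we use \eqref{gap}. Thus $\psi^o=\Oa(y)$ and $\psi^o_y=\Oa(1)$. Together with \eqref{ker}, this gives the bounds on $\Psi,\bar u,\bar v$. Only the absolute bounds \eqref{mom} on $\Theta$ entered the constants.
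\end{proof}

Let $C_1$ be the constant given by the lemma in $|\bar v|\le C_1Y$, and let $J_-=\min_{y\le2d}J$. We fix
\[
z_0=\frac1{C_1+4},\qquad \gamma_0=\min\Big(1,\frac{c_*}{8d^2}\Big),\qquad \lambda=\frac{2(C_1+4)}{J_-}.
\]

\begin{lemma}\label{profile}
For $y\le2d$ we have
\begin{equation}\label{HJ}
J\phi_t+C_1zg-g(1-g)\le-2zg .
\end{equation}
With $\beta=q_w^2b$, we also have
\begin{gather}
S=\Oa(\jb Y^2\Theta),\qquad q\Omega_Y=-\Theta\big(\beta+\Oa(\eps\jb Y)\big),\label{Sbound}\\
\bar u=\Oa(Y),\qquad \bar u=J_w\int_0^Y\Omega\,dY'+\Oa(\delta\jb Y),\label{ubar}\\
\cE_0(0)+\cE_1(0)+\cE_2(0)\le C\eps^2 .\label{init}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{HJ} says that $J\gamma'z^2+g\big((C_1+2)z+g-1\big)\le0$. For $z\le z_0$ this holds because $g-1\le-(C_1+2)z$. For $z\ge z_0$ we have $g=2\gamma z\le2z$, so the left side is at most $\big(2(C_1+4)-\lambda J_-\big)\gamma z^2=0$.

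Next,
\[
\Omega_Y=-g\Omega+\delta(q\kappa)_yb\Theta .
\]
With \eqref{gfacts}, this gives the second formula in \eqref{Sbound}. It also gives $\eps^{-1}\partial_Y(\Omega_Y+\Omega)=\Oa(\jb Y^2\Theta)$. We have $|\Theta_t|\le C\eps Y^2\Theta$, hence $b_t=\Oa(1)$. For $y\le2d$ and small $V$,
\[
m\le\exp\big((z_0V^2/2+4\gamma_0d^2)/\nu\big)\le e^{c_*/\nu},
\]
so $\mathfrak e=\Oa(\Theta)$. The bound on $S$ now follows from \eqref{o2}.

For \eqref{ubar}, integrate $\bar u_Y=J\Omega+\delta J\omega^o-\delta^2\Psi_{xx}$ from $Y=0$. We use $\delta Y\le2d$ and $J-J_w=\Oa(\delta Y)$.

Finally, $|\phi-z|\le Cz^2$. Distinguishing $\eps Y^2\le1$ from $\eps Y^2\ge1$, we find
\begin{equation}\label{close}
|\Theta^{\rm in}-\kappa\Theta|\le C\eps Y^2\Theta .
\end{equation}
Hence at $t=0$ we have $b^{\rm in}-b=\Oa(\eps)$ and $J\xi=b^{\rm in}\Theta^{\rm in}-\kappa b\Theta=\Oa(\eps\jb Y^2\Theta)$. This gives \eqref{init}, where for $\cE_2=-(A_1(J\xi),\varphi_1)$ we use \eqref{ker}.
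\end{proof}

\section{Weighted norms of the vorticity}\label{s:vort}

We begin with bounds on the stream function and a Poincar\'e inequality.

\begin{lemma}\label{stream}
Let $s\in\{0,\frac12\}$ and $N_i^2=\int W_i|\xi_i|_s^2$. Then
\begin{gather}
\sup_Y|\varphi_i|_s+\int Y|\xi_i|_s\le CN_i,\qquad \sup_YZ_i|\partial_Y\varphi_i|_s\le C_*N_i,\qquad \int_0^{\theta^4}Y|\xi_1|_s\,dY\le\theta N_1,\label{st1}\\
\int\big(|\partial_Y\varphi_1|_s^2+Y^{-2}|\varphi_1|_s^2\big)\le C\int Y^2|\xi_1|_s^2\le C\theta^{-2}N_1^2 .\label{st2}
\end{gather}
\end{lemma}

\begin{proof}
The last bound in \eqref{st1} follows from $Y\le\theta^{-1}\zeta$ on $[0,1]$ and the Cauchy--Schwarz inequality. With \eqref{mom} it gives $\int Y|\xi_i|_s\le CN_i$. By \eqref{ker} and \eqref{comm},
\[
|\partial_Y\varphi_i|_s+Y^{-1}|\varphi_i|_s\le C\int_0^\infty\min(1,Y'/Y)\,|\xi_i|_s\,dY' .
\]
This proves the rest of \eqref{st1}, since $\zeta\le C_*Y$ and $\int|\xi_0|_s\le CN_0$. Hardy's inequalities give \eqref{st2}.
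\end{proof}

\begin{lemma}\label{poinc}
Let $\mathfrak a=\int\xi_0$ and $\cS=\sqrt{\eps\cD_0}+\delta\sqrt{\cE_0}$. For any Fourier multiplier $\Pi$ in $x$ of norm at most one, and for $0\le s\le1$,
\begin{equation}\label{P1}
|\Pi\xi_0|\le C(\jb Y\Theta)^{1/2}\big(\sqrt{\eps\cD_0}+|\Pi\mathfrak a|\big),\qquad |\mathfrak a|_{s-1}\le C\delta\int Y|\xi_0|_s .
\end{equation}
Consequently, for every $K\ge1$,
\begin{equation}\label{P2}
|\xi_0|_{-1}\le C(\jb Y\Theta)^{1/2}\cS,\qquad \cP\le CK^{-1}\cK_1+CK^5(\cD_0+\cK_0).
\end{equation}
\end{lemma}

\begin{proof}
Since $m$ is increasing, $|h_0(Y)-h_0(0)|\le(Ym\,\eps\cD_0)^{1/2}$. Equivalently,
\[
|\xi_0-h_0(0)\Theta|\le(Y\Theta\,\eps\cD_0)^{1/2}.
\]
Integrating in $Y$ gives $|\Pi h_0(0)|\le C(\sqrt{\eps\cD_0}+|\Pi\mathfrak a|)$, and the first bound in \eqref{P1} follows. By \eqref{constr},
\[
J_w\int\xi=\int(1-e^{-\delta Y|D|})(J\xi)+\int(J_w-J)\xi ,
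\]
which gives the second bound. Taking $\Pi=\jb D^{-1}$ and $s=0$, we get the first bound in \eqref{P2}.

Now let $\Pi$ be the projection on $|k|\le K/\eps$. The other frequencies contribute at most $CK^{-1}\cK_1$ to $\cP$. We have $|\Pi\xi_1|\le2K^2|\Pi\xi_0|$ and
\[
|\Pi\mathfrak a|^2\le CK\eps^{-1}|\mathfrak a|_{-1/2}^2\le CK\eps V^2\cK_0 .
\]
Inserting this in \eqref{P1} completes the proof.
\end{proof}

Let $P=\eps^{-1}(\xi_Y+\xi)|_{Y=0}$ be the flux of $\xi$ at the wall. For each $i$ write $JA_iq=(1+R)A_i$, so that $R=JR_q$. By \eqref{comm}, $R$ and $\partial_YR$ have norms at most $C\sigma$ and $C\delta$ on $H^s(\mathbb T)$ for $|s|\le1$.

\begin{proposition}\label{weighted}
We can fix $\sigma$ and then $\mu$ so that, for all small $\theta$, all small $\eps,V$ and $i=0,1$,
\[
\tfrac12\cE_i'+\tfrac12\cD_i+\rho_1\cK_i\le C_*(1+\cD_0)\cE_i+C\cS+\cR_i .
\]
Here
\[
\cR_0=\big|\big((1+R)A_0P,\ \xi_0|_{Y=0}\big)_{L^2(\mathbb T)}\big|,\qquad \cR_1=C\theta^2\cD_2+C_*\cP .
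\]
\end{proposition}

\begin{proof}
We drop the index $i$ from $A,Z,W,h,\cE,\cD,\cK,\cL$ and write $\eta=\xi_i$. Multiply \eqref{xieq} by $q$, apply $A$, and pair the result with $JW\eta$. This gives
\[
\tfrac12\cE'=\frac1{2\eps}(J\phi_tW\eta,\eta)+\rho'(\Lambda\eta,JW\eta)+I_1+\dots+I_5,
\]
where, with $F=\eta_Y+\eta$,
\begin{align*}
I_1&=\eps^{-1}\big((1+R)F_Y,Z^2h\big)+\nu\big((1+R)\eta_{xx},W\eta\big),\\
I_2&=-\big(A(q\bar u\xi_x+q\bar v\xi_Y),JW\eta\big),&
I_3&=\big(A(q\Omega_Y\varphi_x-q\Omega_x\varphi_Y),JW\eta\big),\\
I_4&=\big((1+R)A(\varphi_x\xi_Y-\varphi_Y\xi_x),W\eta\big),&
I_5&=\big(A(qS),JW\eta\big).
\end{align*}
We have $F=\Theta(h_Y+(1-g)h)$ and $\eta_Y=\Theta h_Y-g\eta$. So \eqref{gfacts} and \eqref{Lam} give
\begin{equation}\label{basic}
\int W|F|^2\le C\eps\cD,\qquad \int W|\eta_Y|^2\le C(\cE+\eps\cD),\qquad \cK\le C\cE+\cL+\cD .
\end{equation}
We also use $YZ'\le C_*Z$ and $(\zeta')^2\le\theta^2+C_*\zeta^2$. Since $\zeta'$ is supported in $[0,1]$, the second inequality shows that $C\eps^{-1}\|\zeta'\xi_1\|^2$ is bounded by $\cR_1$.

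\smallskip
\emph{Step 1. Diffusion and transport.} Integrate by parts in $I_1$. The boundary term is bounded by $\cR_0$ if $i=0$, and vanishes if $i=1$. Because $g=1$ at $Y=0$, a further integration by parts gives
\begin{align*}
-\big(F,(Z^2h)_Y\big)={}&-\int Z^2\Theta|h_Y|^2-\frac12\int\big(g(1-g)+g_Y\big)W|\eta|^2\\
&-\big(ZZ'\Theta(2h_Y+(1-g)h),h\big).
\end{align*}
The last term, divided by $\eps$, is at most $\frac14\cD+C\eps^{-1}\|Z'\eta\|^2+C_*\cE$. The term with $g_Y$, divided by $\eps$, is at most $C\cE$. By \eqref{basic}, the interior terms of $I_1$ that contain $R$ or $\partial_YR$ are at most
\[
C\sigma\big(\cD+\cE+\eps^{-1}\|Z'\eta\|^2\big)+CV(\cD+\cE).
\]

Since $\bar u_x+\bar v_Y=0$ and $|\bar v|\le C_1z/\eps$, the principal part of $I_2$ is
\[
-(\bar u\eta_x+\bar v\eta_Y,W\eta)=\tfrac12(\bar vW_Y\eta,\eta)\le\frac{C_1}{2\eps}\int zgW|\eta|^2+C_*\cE .
\]
By \eqref{comm}, the commutator with $q\bar u$ contributes at most
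\[
C\int W\big(\rho|\eta|_{1/2}+|\eta|\big)|\eta|_{1/2}\le C\rho\cK+C_*\cE .
\]
The commutator with $q\bar v$ contributes at most
\[
C\sigma\int YW|\eta_Y||\eta|\le\frac{C\sigma}\eps\int Z^2z\big(|h_Y|+gm|\eta|\big)|\eta|\le C\sigma\cD .
\]
We add these bounds and apply \eqref{HJ} to obtain
\begin{equation}\label{step1}
\frac1{2\eps}(J\phi_tW\eta,\eta)+I_1+I_2\le-\big(\tfrac34-C\sigma-CV\big)\cD+C\rho\cK+C_*\cE+\cR_i .
\end{equation}

\smallskip
\emph{Step 2. The shear term.} The part of $I_3$ containing $\Omega_x$ is at most $C\int Z^2|\partial_Y\varphi_i||\eta|\le C_*\cE$, by \eqref{st1}. Put $f=JZ^2\eta$. Then
\[
\int\jb Y|f|\le C\sqrt\cE,\qquad \int\jb Y|f|_{1/2}\le C\sqrt\cK .
\]
Since $\Theta W=Z^2$, formula \eqref{Sbound} shows that the other part of $I_3$ equals $-(A((\beta+r)\varphi_x),f)$, with $r=\Oa(\eps\jb Y)$. By \eqref{st1} and \eqref{comm}, the term with $r$ is at most $C\eps\cK$. The commutator of $A$ with $\beta$ contributes at most $C\rho\cK+C_*\cE$.

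We are left with $(\beta\partial_x\varphi_i,f)$. We decompose
\[
\varphi_i=\cG f+\cG\big(J(1-Z^2)\eta\big)+\cG(R_J\eta).
\]
By \eqref{ker}, \eqref{comm} and \eqref{st1}, the $H^{1/2}(\mathbb T)$ norms of the last two terms are bounded, uniformly in $Y$, by $C\theta\sqrt\cK$ and $C(\rho\sqrt\cK+\sqrt\cE)$. For the first term we use that $\beta$ is real and independent of $Y$, and that $\partial_x\cG$ is skew-symmetric:
\[
(\beta\partial_x\cG f,f)=\tfrac12\big((\beta\partial_x\cG-\partial_x\cG\beta)f,f\big).
\]
The operator on the right has the kernel $\hat\beta_{k-l}(l\cG_l-k\cG_k)$, up to a factor of modulus one. By \eqref{ker}, the expression is at most $C(\int\jb Y|f|)^2\le C\cE$. Altogether,
\begin{equation}\label{step2}
|I_3|\le C(\rho+\theta+\eps)\cK+C_*\cE .
\end{equation}

\smallskip
\emph{Step 3. Nonlinear terms and source.} By \eqref{prod},
\[
|A(\varphi_x\xi_Y-\varphi_Y\xi_x)|_{-1/2}\le C_*\big(|\varphi_i|_{1/2}|\partial_Y\xi_0|+|\varphi_0||\eta_Y|+|\partial_Y\varphi_i||\xi_0|+|\partial_Y\varphi_0||\eta|_{1/2}\big).
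\]
With \eqref{st1} and \eqref{basic}, this yields
\[
|I_4|\le C_*\big(\sqrt{\cE_0}+\sqrt{\eps\cD_0}\big)\cK+C_*\sqrt{\cE_0}\,\cD .
\]
By \eqref{Lam}, $\sqrt{\cD_0}\,|k|\le(1+\cD_0)\Lambda+\nu k^2$. Hence
\begin{equation}\label{step3}
|I_4|\le o(1)\big(\cK+\cD+(1+\cD_0)(\cE+\cL)\big).
\end{equation}
In $I_5$ we move all derivatives onto $S$, using $\eta=\jb{\eps D}^{2i}\xi_0$. By \eqref{Sbound} and \eqref{P2},
\[
|I_5|\le C\int\jb Y^2|\xi_0|_{-1}\le C\cS .
\]

\smallskip
\emph{Step 4. Choice of the radius.} The commutator $[\Lambda^{1/2},J]$ is bounded on $L^2(\mathbb T)$ uniformly in $\nu$. So \eqref{rho} gives
\[
\rho'(\Lambda\eta,JW\eta)\le-\tfrac12J_-\rho(\mu+\cD_0)\cL+C_*(1+\cD_0)\cE .
\]
Add this to \eqref{step1}--\eqref{step3}, and add $\rho_1\cK$ to both sides. Suppose that $\theta\le\rho_1$ and $o(1)\le\rho_1$. Then the total coefficient of $\cK$ on the right is at most $C\rho$, and by \eqref{basic}
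\[
C\rho\cK\le C\rho\cL+C\sigma\cD+C\cE .
\]
These constants $C$ are independent of $\sigma,\mu,\theta$. We fix $\sigma$ so small that the terms $C\sigma\cD$ add up to at most $\frac18\cD$. We then fix $\mu$ so large that $\frac14J_-\mu\ge C$. The terms with $o(1)$ and $V$ are absorbed for small $\eps$ and $V$.
\end{proof}

\section{The boundary term and the kinetic energy}\label{s:bd}

It remains to control $\cR_0$ and $\cD_2$.

\begin{proposition}\label{bdry}
We have $\cR_0\le o(1)(\cD_0+\cD_2+\cP)+C\cS$.
\end{proposition}

\begin{proof}
Apply $\int e^{-\delta Y|D|}(\cdot)\,dY$ to \eqref{xieq}. The time derivative disappears by \eqref{constr}. We integrate by parts, using $F_2|_{Y=0}=0$ and $\delta/\eps=V$. The terms with $\nu D^2$ cancel, and we find
\begin{gather*}
P=-V|D|\xi|_{Y=0}+\int e^{-\delta Y|D|}S+P_1,\\
P_1=\int e^{-\delta Y|D|}\big(V|D|\xi-\partial_xF_1-\delta|D|F_2\big).
\end{gather*}
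We shall use repeatedly that
\begin{equation}\label{gain}
|A_0f|_{s+j}\le C\eps^{-j}|A_1f|_s,\qquad j=0,1,2 .
\end{equation}
By the trace inequality and \eqref{gain}, the first term of $P$ contributes to $\cR_0$ at most
\[
CV\big|\xi_0|_{Y=0}\big|_{1/2}^2\le CV\int_0^1|\xi_0|_1\big(|\xi_0|+|\partial_Yh_0|\big)dY\le CV(\cD_2+\cD_0).
\]
By \eqref{Sbound} and \eqref{P2}, the second term contributes at most $C\cS$.

Let $n=\int\jb Y^2|\xi_1|$. Then $\eps^{-1}n^2\le C(\cD_2+\cP)$, and $|\varphi_1|+|\partial_Y\varphi_1|\le Cn$ for all $Y$. We claim that
\begin{equation}\label{claim}
|A_0P_1|\le o(1)\,\eps^{-1}n .
\end{equation}
By \eqref{P1} and \eqref{gain}, $\big|\xi_0|_{Y=0}\big|\le C(\sqrt{\eps\cD_0}+Vn)$. So the claim implies the proposition.

To prove \eqref{claim}, recall that $\delta\eps^{-2}=V\eps^{-1}$. By \eqref{comm} and \eqref{prod},
\[
\int|A_1F_2|_{-1}\le Cn+C_*\sqrt{\cE_0}\,n,\qquad \int|A_1(\varphi_Y\xi)|\le C_*\sqrt{\cE_0}\,n .
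\]
With \eqref{gain}, these bounds handle $V|D|\xi$, the term with $F_2$, and the quadratic part of $F_1$. For the linear part $F_1^{\rm lin}=\bar u\xi+\varphi_Y\Omega$, it suffices to show that
\begin{equation}\label{cancel}
\Big|A_1\int e^{-\delta Y|D|}F_1^{\rm lin}\Big|_{-1}\le C\delta n .
\end{equation}
Replacing $e^{-\delta Y|D|}$ by $1$ causes an error of this size, because $\int Y|A_1F_1^{\rm lin}|\le Cn$. The last inequality in \eqref{ker} gives
\[
\Big|A_1\Big(\varphi_Y+J_w\int_Y^\infty\xi\,dY'\Big)\Big|_{-1}\le C\delta n .
\]
Combining this with \eqref{ubar}, we see that up to an error of the same size $\int F_1^{\rm lin}$ equals
\[
J_w\int_0^\infty\xi(Y)\int_0^Y\Omega\,dY'\,dY-J_w\int_0^\infty\Omega(Y)\int_Y^\infty\xi\,dY'\,dY .
\]
This vanishes by Fubini's theorem, which proves \eqref{cancel}.
\end{proof}

\begin{proposition}\label{kinetic}
With $c_0=J_-/4$,
\[
\tfrac12\cE_2'+c_0\cD_2\le\big(C\theta^{-1}+o(1)\big)\cK_1+C_*(\cE_1+\cP)+C\cS .
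\]
\end{proposition}

\begin{proof}
Pair \eqref{xieq} with $-A_1^2\varphi$. There are no boundary terms, by \eqref{constr}. Since $J\xi=\Delta_\delta\varphi$ and $\rho'\le0$, we get
\begin{align*}
\tfrac12\cE_2'+\eps^{-1}\big(\xi_1,A_1(J\xi)\big)\le{}&\eps^{-1}(\xi_1,\partial_Y\varphi_1)-(A_1S,\varphi_1)\\
&-(A_1F_1,\partial_x\varphi_1)-(A_1F_2,\partial_Y\varphi_1).
\end{align*}
By \eqref{comm}, the second term on the left is at least $2c_0\cD_2$ once $\sigma$ is small. We include this requirement in the choice of $\sigma$. By \eqref{st2}, the first term on the right is at most $c_0\cD_2+C_*\cP$. By \eqref{Sbound}, \eqref{ker} and \eqref{P2}, the second is at most $C\int Y|\xi_0|_{-1}\le C\cS$.

Since $\bar u,\bar v=\Oa(Y)$, the linear parts of $F_1$ and $F_2$ contribute at most
\[
C\int\big(Y|\xi_1|_{1/2}+\Theta|\partial_Y\varphi_1|_{1/2}\big)|\varphi_1|_{1/2}+C\int Y|\xi_1||\partial_Y\varphi_1|\le C\theta^{-1}\cK_1+C_*\cE_1 ,
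\]
where we used Lemma \ref{stream}. By \eqref{prod}, the quadratic parts contribute at most
\[
C_*\int\Big(|\xi_0||\varphi_1|_{1/2}|\partial_Y\varphi_1|_{1/2}+|\partial_Y\varphi_0||\xi_1|_{1/2}|\varphi_1|_{1/2}+|\varphi_0||\xi_1||\partial_Y\varphi_1|_{1/2}\Big).
\]
We have $|\partial_Y\varphi_0|+Y^{-1}|\varphi_0|\le C\sqrt{\cE_0}$. So \eqref{st1} and \eqref{st2} bound this expression by $C_*\sqrt{\cE_0}\,\cK_1=o(1)\cK_1$.
\end{proof}

\section{Proof of the \emph{a priori} estimate and of the main theorem}\label{s:end}

\begin{proof}[Proof of Theorem \ref{apriori}]
The first part of \eqref{concl} is in Lemma \ref{outer}. For the second, let
\[
\cE=B\cE_0+\cE_1+\theta^{3/2}\cE_2,
\]
with $B\ge1$ to be chosen. We add the inequalities of Propositions \ref{weighted} and \ref{kinetic} with these weights and use Proposition \ref{bdry}. Fix $\theta\le\rho_1$ so small that $C\theta^2\le\frac12c_0\theta^{3/2}$ and $C\theta^{1/2}\le\frac14\rho_1$. For small $\eps,V$ we obtain
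\begin{multline*}
\tfrac12\cE'+\tfrac B2\cD_0+B\rho_1\cK_0+\tfrac12\rho_1\cK_1+\tfrac12c_0\theta^{3/2}\cD_2\\
\le C_*(1+\cD_0)\cE+C_*\cP+B\,o(1)(\cD_0+\cD_2+\cP)+CB\cS ,
\end{multline*}
where $C$ and $C_*$ do not depend on $B$.

We now apply \eqref{P2}. Choosing first $K$ and then $B$ large, we arrange that
\[
(C_*+1)\cP\le\tfrac12\rho_1\cK_1+\tfrac B8\cD_0+B\rho_1\cK_0 .
\]
We then take $\eps$ and $V$ so small that $B\,o(1)\le\min(\frac18,\frac12c_0\theta^{3/2})$. Finally, $CB\cS\le\frac B8\cD_0+\cE+CB\eps$. Therefore
\[
\cE'+\tfrac B4\cD_0\le C_*(1+\cD_0)\cE+CB\eps .
\]
Since $\int_0^{T_*}\cD_0\,dt\le1$, Gr\"onwall's inequality and \eqref{init} give \eqref{concl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis means that $\eps\le c^2$ and $V\le c$. Choose $c$ so small that Theorem \ref{apriori} applies and $C'\eps<\sqrt\eps$. The quantities in \eqref{boot} are continuous in time, and the inequalities are strict at $t=0$. Hence \eqref{concl} and Lemma \ref{outer} hold on $[0,T]$. All parameters are now fixed, and $C$ may depend on them.

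Let $u^o$ be given by \eqref{BS} with $\psi^o$ in place of $\psi$. By \eqref{close} we have $\int|\kappa\Theta-e^{-Y}|\le C\eps$, and hence $b=U+O(\eps)$ uniformly. By \eqref{ker},
\[
\partial_Y\cG(J\Omega)=-b\int_Y^\infty\kappa\Theta\,dY'+O(\delta)=-Ue^{-Y}+O(\eps).
\]
Moreover $\|\varphi_Y\|_{L^\infty}\le C\sqrt{\cE_0}\le C\sqrt\eps$ and $|\psi^b_x|\le C\delta$. Thus
\begin{equation}\label{fin1}
\|u^\nu-u^o+e^{-Y}U\nabla x\|_{L^\infty((0,T)\times\cO)}\le C\sqrt\eps .
\end{equation}
At the wall, $\delta J\omega=b+J\xi$, and $\|\xi|_{Y=0}\|_{L^\infty(\mathbb T)}\le C\cS$ by \eqref{P2}. Since $\int_0^T\cS^2dt\le C\eps^2$,
\begin{equation}\label{fin2}
\big\|\delta J\omega|_{y=0}-U\big\|_{L^2(0,T;L^\infty(\mathbb T))}\le C\eps .
\end{equation}
We have $\delta\le c\sqrt\nu\to0$. So \eqref{o1} shows that $u^\nu-u^o\to0$ in $L^\infty(0,T;L^2_{\rm loc}(\overline\cO))$, and uniformly away from the wall.

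It remains to identify the limit of $u^o$. The functions $\omega^o$ are supported in $y\ge d$, are bounded in $L^1\cap L^\infty$, and have bounded first moments. By \eqref{outeq} they are equicontinuous in time as distributions. Along a subsequence they converge weakly, uniformly in $t$. By the Biot--Savart law, $u^o$ and $U$ then converge uniformly. We may pass to the limit in \eqref{outeq}, because $u^\nu-u^o=O(\delta)$ on the support of $\omega^o$.

The limit is an Euler flow with suction $V_\infty$ whose vorticity is bounded and vanishes near the wall. Such a flow is unique by Yudovich's energy argument \cite{Yu}. Indeed, the difference $w$ of two such flows is square integrable and tangent to the wall. The only additional term in the energy identity for $w$ is $-\frac12V_\infty\int_{\partial\cO}|\mathbf s||w|^2$, which is nonpositive. Hence the whole sequence converges: $u^o\to u^E$ and $U\to U^E$ uniformly. Together with \eqref{fin1} and \eqref{fin2}, this proves the theorem.
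\end{proof}

\appendix
\section{Proof of some estimates}\label{s:app}

\begin{proof}[Proof of \eqref{ker}]
The interval of integration in $\cG_k$ has length $2\min(Y,Y')$. The first two bounds follow from $e^{-\delta|k|r}\le1$ and $|\partial_k(ke^{-\delta|k|r})|\le1$. With $\alpha=\delta|k|$,
\[
\partial_Y\cG_k=-e^{-\alpha Y'}\cosh(\alpha Y)\quad(Y<Y'),\qquad \partial_Y\cG_k=e^{-\alpha Y}\sinh(\alpha Y')\quad(Y>Y').
\]
In the first case $1-\alpha Y'\le-\partial_Y\cG_k\le1$. In the second case we use $\sinh(\alpha Y')\le(Y'/Y)\sinh(\alpha Y)$ and $\sinh(\alpha Y')\le\alpha Y'e^{\alpha Y'}$.
\end{proof}

\begin{proof}[Proof of \eqref{comm}]
The operator $R_a$ has the matrix $\hat a_{k-l}(\tau_{kl}-1)$, where $\tau_{kl}=A_i(k)/A_i(l)$. We have $\eps/\jb{\eps k}\le\sigma/\jb{\sigma k}$. Peetre's inequality and the subadditivity of $\Lambda$ then give
\[
\tau_{kl}\le C\jb{k-l}^6e^{\rho\Lambda(k-l)},\qquad |\log\tau_{kl}|\le C\jb{k-l}^2\Big(\rho+\frac\sigma{\jb{\sigma l}}\Big).
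\]
Now use $|\tau-1|\le\max(\tau,1)|\log\tau|$, together with $\sigma/\jb{\sigma l}\le\min(\sigma,\jb l^{-1})$ and $\rho\le\sigma\le\rho_*$. Young's inequality on $\mathbb Z$ gives \eqref{comm}.
\end{proof}

\begin{proof}[Proof of \eqref{prod}]
Write $\jb k^sA_i(k)=\varpi(k)e^{\rho\Lambda(k)}$. Up to constants depending on $\sigma$, the function $\varpi$ is $\jb k^{s+4}$ if $i=1$ and $\jb k^{s+2}(\jb k/\jb{\eps k})^2$ if $i=0$. Both are nondecreasing in $|k|$ and doubling, uniformly in $\eps$. Hence $\varpi(k)\le C_*(\varpi(l)+\varpi(k-l))$. The result follows from the subadditivity of $\Lambda$, Young's inequality and
\[
\sum_ke^{\rho\Lambda(k)}|\hat f_k|\le C|e^{\rho\Lambda}f|_1\le C_*|A_0f|_{-1}.\qedhere
\]
\end{proof}

\end{document}
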